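\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\mcl}{\mathcal}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Exact boundary exponents and dimension bounds for the Liouville quantum gravity metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $\gamma\in(0,2)$, consider the $\gamma$-Liouville quantum gravity (LQG) metric of a free-boundary Gaussian free field with a logarithmic singularity at a boundary point. For two special strengths of the singularity, we compute the exponent for the probability that a growing metric ball comes close to this point before it touches the boundary. The exponents are explicit functions of $\gamma$ and the LQG dimension $d_\gamma$.

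H\"older's inequality turns these formulas into constraints on $d_\gamma$. For $\gamma=\sqrt{8/3}$ the constraints force $d_\gamma=4$, which gives a derivation of this value that uses neither random planar maps nor the Brownian map. For every other $\gamma\in(0,2]$ they improve the bounds of Ding and Gwynne. In particular, $d_\gamma\le\frac35(4+\gamma^2)$ for $\gamma\le\sqrt{8/3}$, and the reverse inequality holds for $\gamma\ge\sqrt{8/3}$. Thus $d_{\sqrt2}\le 3.6$ and $d_2\ge 4.8$. We also obtain a new lower bound for $\gamma\le1$.
\end{abstract}

\section{Introduction}
\label{sec-intro}

A $\gamma$-Liouville quantum gravity (LQG) surface is a planar domain whose geometry is distorted by the exponential of a Gaussian free field (GFF) $h$. Its metric was constructed for all $\gamma\in(0,2)$ in~\cite{dddf,gm-unique} as the limit of Liouville first passage percolation (LFPP), in which paths are weighted by a regularization of $e^{\xi h}$. Here $\xi=\gamma/d_\gamma$, and $d_\gamma$ is the Hausdorff dimension of the limiting metric~\cite{dzz,dg,gp-kpz}.

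Computing $d_\gamma$ is a central open problem. The only known value is $d_{\sqrt{8/3}}=4$. It was obtained in~\cite{dg} by comparing LFPP with uniform triangulations, whose growth exponent is known by combinatorial methods. The known bounds near $\gamma=\sqrt{8/3}$ start from this value and control how the LFPP exponent varies with $\xi$. Ding and Gwynne~\cite{dg} proved one differential inequality for this exponent, and Gwynne and Pfeffer~\cite{gp} proved one in the opposite direction. Cardoso-Perell\'o and Contreras-Hip~\cite{cc} recently obtained strict improvements of the bounds of~\cite{gp} by refining length estimates for LFPP geodesics. Ang~\cite{ang} showed that $d_\gamma\ge2+\gamma^2/2$. For small $\gamma$, Ding and Goswami~\cite{dgos} gave a non-explicit lower bound which contradicts the prediction of Watabiki~\cite{wat}.

In this paper we find exact identities which hold for the LQG metric at every $\gamma\in(0,2)$. The idea is to cut the surface along an independent SLE curve and to follow the distance from an interior point to the boundary. Sheffield's quantum zipper~\cite{zipper} says that cutting preserves the law of a suitable field. So a cut of diameter $\delta$ shortens the expected distance by an amount comparable to its capacity $\delta^2$. On the other hand, the cut matters only if the metric ball around the interior point gets to it before touching the rest of the boundary. This determines the exponent for the probability of the latter event.

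One can cut with either $\mathrm{SLE}_{\gamma^2}$ or $\mathrm{SLE}_{16/\gamma^2}$, which gives two exponents. Translation invariance gives a third. All three belong to one exponential family of measures, and the resulting convexity constraint is an inequality for $d_\gamma$. We do not determine $d_\gamma$ for $\gamma\neq\sqrt{8/3}$, nor do we disprove Watabiki's prediction at any new value of $\gamma$. Section~\ref{sec-wat} explains what the prediction says about our exponents.

Some ingredients have appeared in other settings. Miller and Sheffield used the stationarity of the zipper to build quantum Loewner evolution~\cite{qle}, and Ang used it to derive BPZ equations in Liouville theory~\cite{ang-zipper}. Our use of Jensen's inequality to remove extra noise from the field is modeled on~\cite[Lemma 2.5]{dg}.

\subsection*{Definition of the model}

Fix $\gamma\in(0,2)$ and set
\[
\xi:=\frac{\gamma}{d_\gamma},\qquad Q:=\frac2\gamma+\frac\gamma2,\qquad \lambda:=1-\xi Q .
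\]
Thus $\lambda$ is the LFPP distance exponent of~\cite{gp}. By~\cite{ang} we have $\lambda\ge0$, so $\xi\le1/Q<1/2$.

Let $\HH$ be the upper half-plane. For $x\in\RR$ write $\BB_r(x):=\{z\in\HH:|z-x|<r\}$ and $\BB_r:=\BB_r(0)$. Let $h$ be a free-boundary GFF on $\HH$, let $h_r(x)$ be its average over the semicircle $\HH\cap\partial\BB_r(x)$, and normalize so that $h_1(0)=0$. Modulo additive constant, the law of $h$ is invariant under scaling and real translations. The process $t\mapsto h_{e^t}(0)$ is a two-sided Brownian motion with variance $2|t|$. On $\BB_\rho$, the field $h-h_\rho(0)$ is centered Gaussian with covariance
\begin{equation}\label{eqn-cov}
G(z,w)+2\log\rho,\qquad G(z,w):=-\log|z-w|-\log|z-\bar w| .
\end{equation}

Let $\Phi$ be a GFF plus a continuous function on a domain, and let $D_\Phi$ be its LQG metric. We use the following known properties.
\begin{enumerate}[(I)]
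\item $D_\Phi$ is a length metric which induces the Euclidean topology. Lengths of paths in an open set are determined by the restriction of $\Phi$ to that set. Adding a continuous function $g$ to $\Phi$ multiplies the length element by $e^{\xi g}$~\cite{gm-unique}.
\item If $f$ is a fixed conformal map, then a.s.\ for every path $P$, the length of $f(P)$ for $\Phi$ equals the length of $P$ for $\Phi\circ f+Q\log|f'|$~\cite{gm-conf}.
\item For the whole-plane GFF, the internal distance between two given points of a given disk has finite moments of all positive orders less than $4d_\gamma/\gamma^2$, hence of order 2~\cite[Proposition 3.9]{dfgps}.
\item $D_h$ extends continuously to a metric on $\HH\cup\RR$ which induces the Euclidean topology~\cite{hm}.
\end{enumerate}

We work with the fields
\[
\Phi_{a,s}(z):=h(z)+a\log|z|+s\log\im z .
\]
We write $\PP_{a,s}$ for the law of $\Phi_{a,s}$, and we omit $s$ when it is zero. For $w\in\HH$, let $\mcl B_\delta(w)$ be the open $D_\Phi$-ball centered at $w$ with radius $D_\Phi(w,\BB_\delta)$. Let
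\[
E_\delta(w):=\{\text{$\mcl B_\delta(w)$ is contained in a compact subset of $\HH$}\} .
\]
This is the event that the ball grown from $w$ reaches $\BB_\delta$ before it reaches the boundary. It is determined by the restriction of $\Phi$ to $\{|z|>\delta/2\}$, viewed modulo additive constant. For a fixed compact set $A\subset\HH$, put
\[
\pi_{a,s}(\delta):=\int_A\PP_{a,s}[E_\delta(w)]\,dw .
\]

\section{Main results}
\label{sec-results}

Our first theorem gives the decay rate of $\pi_a$ for three values of $a$.

\begin{thm}[Exact exponents]\label{thm-exponents}
Let $\gamma\in(0,2)$. There is a compact set $A_0\subset\HH$ such that the following holds for each compact $A$ with $A_0\subset A\subset\HH$. As $\delta\to0$, we have $\pi_0(\delta)=\delta^{1+o(1)}$ and
\begin{equation}\label{eqn-exponents}
\pi_{b-2\xi}(\delta)=\delta^{\,2-\xi(Q+b-\xi)+o(1)}\qquad\text{for } b\in\left\{\frac\gamma2,\frac2\gamma\right\}.
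\end{equation}
\end{thm}

For example, when $\gamma=\sqrt{8/3}$ the choice $b=2/\gamma$ gives $\pi_{1/\sqrt6}(\delta)=\delta^{5/6+o(1)}$. The second theorem contains the resulting constraints on $\lambda$. Both theorems are proven in Section~\ref{sec-proof}, by arguments which involve only the given value of $\gamma$.

\begin{thm}[Bounds for $\lambda$]\label{thm-lambda}
Let $\gamma\in(0,2)$.
\begin{enumerate}[(a)]
\item We have $\lambda\le\gamma^2/16+|\gamma/2-2\xi|$.
\item If $d_\gamma\le4$, then
\[
\frac{\xi^2(1+2\xi^2)}{2(1-2\xi^2)}\le\lambda\le\frac16 .
\]
\item If $d_\gamma\ge4$ and $\gamma\ge\sqrt{8/3}$, then $\lambda\ge1/6$.
\end{enumerate}
\end{thm}

The next statement is known, but the following proof makes no use of planar maps.

\begin{cor}\label{cor-four}
We have $d_{\sqrt{8/3}}=4$.
\end{cor}
\begin{proof}
Let $\gamma=\sqrt{8/3}$ and $\xi_0=1/\sqrt6$. Then $\gamma/2=2\xi_0$, $\gamma^2/16=1/6$, and $\lambda-1/6=Q(\xi_0-\xi)$. Part (a) reads $Q(\xi_0-\xi)\le2|\xi_0-\xi|$. Since $Q>2$, this forces $\xi\ge\xi_0$, i.e., $d_\gamma\le4$. The lower bound in (b) is increasing in $\xi$ and equals $1/6$ at $\xi_0$. Hence $\lambda\ge1/6$, which gives $\xi\le\xi_0$.
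\end{proof}

\begin{cor}[Bounds for $d_\gamma$]\label{cor-d}
For $\gamma\in(0,\sqrt{8/3}]$,
\begin{equation}\label{eqn-d-small}
\frac{\gamma}{x_\gamma}\le d_\gamma\le\min\left\{\frac35(4+\gamma^2),\ \frac{8(2+\gamma)^2}{16+8\gamma-\gamma^2}\right\},
\end{equation}
where $x_\gamma$ is the unique solution in $(0,1/2)$ of $2(1-Qx)(1-2x^2)=x^2(1+2x^2)$. For $\gamma\in[\sqrt{8/3},2]$, with $d_2:=\lim_{\gamma\to2}d_\gamma$,
\begin{equation}\label{eqn-d-large}
d_\gamma\ge\frac35(4+\gamma^2).
\end{equation}
\end{cor}
\begin{proof}
The function $\gamma\mapsto d_\gamma$ is increasing~\cite{dg}. By Corollary~\ref{cor-four}, we can therefore apply (a) and (b) in the first range and (c) in the second. Substitute $\xi=\gamma/d_\gamma$ and $\lambda=1-(2+\gamma^2/2)/d_\gamma$.
\end{proof}

The upper bound in~\eqref{eqn-d-small} and the lower bound~\eqref{eqn-d-large} are strictly better than those of~\cite{dg,gp} for every $\gamma\ne\sqrt{8/3}$. The lower bound in~\eqref{eqn-d-small} is strictly better than those of~\cite{dg,gp,ang} for $\gamma\le1$. Table~\ref{table} gives some values. By~\cite[Theorem 1.6]{dg}, it follows that the ball volume exponents of spanning-tree-weighted, bipolar-oriented, and Schnyder-wood-weighted planar maps are at most $3.6$, $3.2$, and $3$, respectively.

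\begin{table}[ht]
\centering
\begin{tabular}{c|c|c|c|c}
$\gamma$ & Bounds from \cite{dg,gp,ang} & With Corollary~\ref{cor-d} & Watabiki & $2+\frac{\gamma^2}{2}+\frac{\gamma}{\sqrt6}$\\ \hline
$1/2$ & $[2.125,\,2.774]$ & $[\mathbf{2.195},\,\mathbf{2.532}]$ & 2.237 & 2.329\\
$1$ & $[2.799,\,3.120]$ & $[\mathbf{2.800},\,\mathbf{3}]$ & 2.851 & 2.908\\
$\sqrt{4/3}$ & $[3.064,\,3.285]$ & $[3.064,\,\mathbf{3.2}]$ & 3.097 & 3.138\\
$\sqrt2$ & $[3.550,\,3.633]$ & $[3.550,\,\mathbf{3.6}]$ & 3.562 & 3.577\\
$\sqrt3$ & $[4.189,\,4.216]$ & $[\mathbf{4.2},\,4.216]$ & 4.212 & 4.207\\
$2$ & $[4.774,\,4.837]$ & $[\mathbf{4.8},\,4.837]$ & 4.828 & 4.816
\end{tabular}
\caption{Bounds for $d_\gamma$, with the new ones in bold. The last column is the quadratic guess of~\cite{dg}. The refinement in~\cite{cc} is not incorporated.}\label{table}
\end{table}

\section{Proofs of Theorems~\ref{thm-exponents} and~\ref{thm-lambda}}
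\label{sec-proof}

Constants $c,C>0$ may change from line to line. They never depend on the scale parameters $\delta,r,\rho$.

\subsection{Distances near the boundary}

In this subsection $a\ge-1$ and $s\in[-1/4,0]$.

\begin{lem}\label{lem-moment}
For $w\in\HH$ there is a path from $w$ converging to $\re w$, contained in $\BB_{2\im w}(\re w)$, whose length for $\Phi_{0,s}$ is bounded in $L^{21/19}$, locally uniformly in $w$.
\end{lem}
\begin{proof}
Let $x=\re w$. Write the internal $D_h$-distance from $x+iy$ to $x+iy/2$, in the disk of radius $y/2$ centered at $x+3iy/4$, as $y^{\xi Q}e^{\xi h_{2y}(x)}Z$. By (II), the law of $Z$ does not depend on $(x,y)$. Near a fixed such disk, $h$ can be coupled with a whole-plane GFF so that their difference is a continuous Gaussian process. So $Z\in L^{7/4}$ by (III) and H\"older's inequality. Also $\|e^{\xi h_{2y}(x)}\|_3\le Cy^{-3\xi^2}$ for bounded $x,y$. Hence the corresponding distance for $\Phi_{0,s}$ has $L^{21/19}$ norm at most $Cy^{\xi(Q+s-3\xi)}$. The exponent is positive since $Q>2$ and $\xi<1/2$. Sum over $y=2^{-n}\im w$.
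\end{proof}

For the field $\Phi_{a,s}$, let $\ell_r:=r^{\xi(Q+a+s)}e^{\xi h_r(0)}$. Given $K>1$ and a small $\eta>0$, call a radius $r\in 8^{\mathbb Z}$ \emph{good} if the following hold.
\begin{enumerate}[(i)]
\item There is a path $\Gamma_r$ in $\HH\cap\{r/2<|z|<5r/8\}$ of length at most $K\ell_r$ whose two ends converge to a negative and a positive real number.
\item Each path in $\HH$ which crosses $\{r/4<|z|<3r/8\}$ has length at least $\ell_r/K$.
\item (Required only if $s=0$.) Each $z\in\HH$ with $3r/8\le|z|\le3r/4$ and $\im z\le\eta r$ is joined to $\RR$ by a path in $\{r/4<|z|<7r/8\}$ of length less than $\ell_r/K$.
\end{enumerate}
When $a=0$, we define $\ell_r(x)$ and goodness at $x\in\RR$ by translation.

\begin{lem}\label{lem-good}
For each $N>0$ there are $K,\eta,C$ such that for $0<u<v$, the probability that $[u,v]$ contains no good radius is at most $C(u/v)^N$.
\end{lem}
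\begin{proof}
The probability $p$ that $r$ is good does not depend on $r$. By Lemma~\ref{lem-moment} and (IV), we can make $p$ as close to 1 as we like by choosing first $K$ and then $\eta$. For (ii) we use here that $s\le0$.

We can write $h(z)=(h^\circ(z)+h^\circ(\bar z))/\sqrt2$ for a whole-plane GFF $h^\circ$. Then goodness of $r$ is determined by the restriction of $h^\circ-h_r^\circ(0)$ to $\{r/8<|z|<7r/8\}$. For events of this form, \cite[Lemma 3.1]{gm-local} says that for each $\alpha>0$, if $p$ is close enough to 1, then the probability that none of $n$ consecutive events occurs is $O(e^{-\alpha n})$.
\end{proof}

Since $Q+a+s>0$, a.s.\ $\ell_r\to\infty$ as $r\to\infty$. So Lemma~\ref{lem-good} shows that metric balls are a.s.\ bounded in the Euclidean sense.

For an open set $\Omega\subset\HH$, we say that a path $P:[0,1)\to\Omega$ \emph{escapes} $\Omega$ if it is bounded but is not contained in any compact subset of $\Omega$. Let $R(w,\Omega)$ be the infimum of the lengths of such paths started from $w$, and let $R(w):=R(w,\HH)$. Note that $R(w,\Omega)\le R(w)$.

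Let $t_*$ be the supremum of the radii of the balls centered at $w$ which are relatively compact in $\HH$. Clearly $R(w)\ge t_*$. Conversely, the open ball of radius $t_*$ is not relatively compact. Take geodesics from $w$ to a sequence of its points which leaves every compact set. By the Arzel\`a--Ascoli theorem, a subsequence converges to an escaping path of length at most $t_*$. Hence $R(w)=t_*$ and the infimum is attained. We call a minimizer a \emph{geodesic to the boundary}. It also follows that
\begin{equation}\label{eqn-E}
E_\delta(w)=\{D_\Phi(w,\BB_\delta)<R(w)\}.
\end{equation}

\subsection{Cutting along an SLE}

Let $b\in\{\gamma/2,2/\gamma\}$. If $d_\gamma\le4$ we also allow $b=2\xi$, which then lies in $[\gamma/2,2/\gamma]$. In all cases $Q\ge b+1/b$. Define $s\le0$, $\sigma\ge0$, $\kappa>0$, and $m>0$ by
\begin{equation}\label{eqn-parameters}
s:=-\frac{\xi b\,(Q-b-1/b)}{2-\xi b},\qquad\sigma^2:=-\frac{8s}{\xi},\qquad\kappa:=\frac{4+\sigma^2}{b^2},\qquad m:=\xi(Q+b+s-\xi).
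\end{equation}
These are chosen so that
\begin{equation}\label{eqn-balance}
2Q-b(2+\kappa/2)=2s .
\end{equation}
For $b\in\{\gamma/2,2/\gamma\}$ we have $s=\sigma=0$ and $\kappa\in\{16/\gamma^2,\gamma^2\}$. For $b=2\xi$ we have
\begin{equation}\label{eqn-s}
s=-\xi\,\frac{1/2-\lambda-2\xi^2}{1-\xi^2}\ge-\frac\xi2>-\frac14 .
\end{equation}

\begin{prop}\label{prop-zipper}
If $A$ is large enough, then $\pi_{b-2\xi,s}(\delta)\ge\delta^{2-m+o(1)}$. If $\sigma=0$, then also $\pi_{b-2\xi}(\delta)\le\delta^{2-m+o(1)}$ for every $A$.
\end{prop}

For the rest of this subsection, lengths refer to the field
\[
\Phi:=\Phi_{b,s}-2\xi\log\max\{|\cdot|,1\},
\]
which equals $\Phi_{b,s}$ in $\BB_1$ and $\Phi_{b-2\xi,s}$ outside $\BB_1$. The reason for this choice is as follows. Suppose that $F\ge0$ depends only on the field in $\BB_\rho$, where $\rho\ge1$, and that $F(\cdot+c)=e^{\xi c}F(\cdot)$ for constants $c$. Weighting the law of $h$ by $\rho^{-\xi^2}e^{-\xi h_\rho(0)}$ and applying Girsanov's theorem gives
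\begin{equation}\label{eqn-normalize}
\EE[F(\Phi)]=\rho^{-\xi^2}\,\EE[F(\Phi_{b,s}-h_\rho(0))].
\end{equation}

Let $V(w):=\EE[R(w)]$. By Lemma~\ref{lem-moment}, $V$ is positive and locally bounded. Moreover, $R(w)$ is the decreasing limit as $\rho\to\infty$ of the infimum over escaping paths contained in $\BB_\rho$. Applying~\eqref{eqn-normalize} to these infima, and using scaling and (II), we get
\begin{equation}\label{eqn-scaling}
V(cw)=c^mV(w),\qquad c>0 .
\end{equation}

Let $B^1,B^2$ be standard Brownian motions, independent of each other and of $h$. Let $W:=(2B^1+\sigma B^2)/b$, which is a Brownian motion with variance $\kappa t$. The centered reverse Loewner flow is defined by
\[
df_t(z)=-\frac{2}{f_t(z)}\,dt-dW_t,\qquad f_0(z)=z .
\]
The map $f_t$ takes $\HH$ conformally onto $\HH\setminus K_t$. For fixed $t$, the set $K_t$ has the law of the hull of chordal $\mathrm{SLE}_\kappa$ from 0 at capacity time $t$~\cite{rs,zipper}. For fixed $z$, the diffusion $f_t(z)$ has generator
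\[
\mcl L=\frac\kappa2\partial_x^2-\frac{2x}{x^2+y^2}\partial_x+\frac{2y}{x^2+y^2}\partial_y .
\]
Fix $M\geq 1$, and for small $r>0$ let $\tau:=r^2\wedge\inf\{t:|W_t|=Mr\}$. The usual deterministic Loewner estimates give $K_\tau\cap\HH\subset\BB_{Cr}$ and $\sup_z|f_\tau(z)-z|\le Cr$.

For $\sigma=0$, the next lemma is a form of~\cite[Theorem 1.2]{zipper}. We adapt the proof given there in order to keep track of the additive constant and to allow $\sigma>0$.

\begin{lem}\label{lem-unzip}
For $w\in\HH$, we have $\EE[R(f_\tau(w),\HH\setminus K_\tau)]\le V(w)$, with equality if $\sigma=0$.
\end{lem}
\begin{proof}
Let $\psi(z):=b\log|z|+s\log\im z$ and $X_t(z):=\re(1/f_t(z))$. By It\^o's formula,
\begin{gather*}
d\log|f_t|=-(2+\kappa/2)\re(f_t^{-2})\,dt-X_t\,dW_t,\\
d\log|f_t'|=2\re(f_t^{-2})\,dt,\qquad d\log\im f_t=2|f_t|^{-2}\,dt,\\
dG(f_t(z),f_t(z'))=-4X_t(z)X_t(z')\,dt .
\end{gather*}
We have $\re(f_t^{-2})+|f_t|^{-2}=2X_t^2$ and $4s=-\xi\sigma^2/2$. So~\eqref{eqn-balance} gives
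\[
\psi\circ f_t+Q\log|f_t'|=\psi+H_t+N_t,
\]
where $H_t$ and $N_t$ are the continuous functions on $\HH$ given by
\[
H_t:=-2\int_0^tX_u\,dB^1_u,\qquad N_t:=-\sigma\int_0^tX_u\,dB^2_u-\frac{\xi\sigma^2}{2}\int_0^tX_u^2\,du .
\]

Fix a large $L$ and let $\rho>L+Cr$. On $\BB_L$, define $h':=h\circ f_\tau-h_\rho(0)+H_\tau$. Let $\phi\in C_c^\infty(\BB_L)$. By~\eqref{eqn-cov}, $\EE[e^{i(h',\phi)}\,|\,B^1,B^2]=Y_\tau$, where
\[
Y_t:=\exp\left(i(H_t,\phi)-\frac12\iint\big[G(f_t(z),f_t(z'))+2\log\rho\big]\phi(z)\phi(z')\,dz\,dz'\right).
\]
By the formula for $dG$, the process $Y_{t\wedge\tau}$ is a bounded martingale driven by $B^1$. Since $|X_t(z)|\le1/\im z$, the process $e^{\xi N_t(z)}$ is a square-integrable martingale driven by $B^2$. Their product is therefore a martingale, and
\[
\EE\big[e^{i(h',\phi)}\big]=Y_0=\EE\big[e^{i(h',\phi)}e^{\xi N_\tau(z)}\big].
\]
Thus $h'$ has the law of $(h-h_\rho(0))|_{\BB_L}$, and $\EE[e^{\xi N_\tau(z)}\,|\,h']=1$ for each $z$.

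By (II), if $P$ is a path in $\BB_L$, then the length of $f_\tau(P)$ for $\Phi_{b,s}-h_\rho(0)$ equals the length of $P$ for $h'+\psi+N_\tau$. If $P$ is determined by $h'$, then by (I) the conditional expectation of this length given $h'$ is the length of $P$ for $h'+\psi$. Furthermore, $f_\tau(P)$ escapes $\HH\setminus K_\tau$ if and only if $P$ escapes $\HH$.

Take $P$ to be nearly shortest for $h'+\psi$ among escaping paths from $w$ in $\BB_L$. By~\eqref{eqn-normalize}, we get the desired inequality with the two infima restricted to paths in $f_\tau(\BB_L)$ and $\BB_L$, respectively. It is an equality if $\sigma=0$, since then $N_\tau=0$. Now send $L\to\infty$, using dominated convergence.
\end{proof}

Let $\varphi\in C_c^\infty(\HH)$ be non-negative, and let $\varphi_\tau$ be the density of the pushforward of $\varphi(w)\,dw$ under $f_\tau$. We have $f_\tau(w)=w-W_\tau-2\tau/w+O(r^3)$ on compact sets, with deterministic bounds for the error and its derivatives. Also $\EE[W_\tau]=0$ and $\EE[W_\tau^2]=\kappa\EE[\tau]$. By Taylor expansion, $\EE[\varphi_\tau]=\varphi+\EE[\tau]\mcl L^*\varphi+O(r^3)$ uniformly. By scaling, $\EE[\tau]=c_Mr^2$ with $c_M>0$. Since the flow is independent of $h$, Lemma~\ref{lem-unzip} gives
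\begin{equation}\label{eqn-gain}
\EE\int\varphi_\tau(z)\big(R(z)-R(z,\HH\setminus K_\tau)\big)\,dz\ \ge\ c_Mr^2\int V\,\mcl L^*\varphi\,dz+O(r^3),
\end{equation}
with equality if $\sigma=0$. We next check that the main term can be positive.

\begin{lem}\label{lem-nonzero}
There is a non-negative $\varphi\in C_c^\infty(\HH)$ with $\int V\,\mcl L^*\varphi\,dz>0$.
\end{lem}
\begin{proof}
If not, then $\mcl LV\le0$ in the sense of distributions. By~\eqref{eqn-scaling}, $V(x+iy)=y^mv(x/y)$ for a positive, locally bounded function $v$. The inequality becomes
\[
\frac\kappa2v''-\frac{4u}{1+u^2}v'+\frac{2m}{1+u^2}v\le0\qquad\text{on }\RR .
\]
Since $mv>0$, it follows that $(1+u^2)^{-4/\kappa}v'(u)$ is a strictly decreasing function. If it is negative somewhere, then $v(u)\to-\infty$ as $u\to+\infty$. If it is positive somewhere, then $v(u)\to-\infty$ as $u\to-\infty$. Both cases contradict $v>0$.
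\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-zipper}]
Let $\ell:=\ell_{\delta/2}=(\delta/2)^{\xi(Q+b+s)}e^{\xi h_{\delta/2}(0)}$. Weighting by $\ell$ adds $-2\xi\log\min\{|z|,1\}$ to the field on $\{|z|>\delta/2\}$. Therefore
\begin{equation}\label{eqn-tilt}
\int_A\EE\big[\ell\,\mathbf 1_{E_\delta(z)}\big]\,dz=(\delta/2)^m\,\pi_{b-2\xi,s}(\delta).
\end{equation}
We must compare the left side with $\delta^2$.

For $\zeta>0$, let $\zeta':=\zeta^{1/3}$. Let $F_\delta$ be the event that $[8\delta,\delta^{1-\zeta}]$ contains a good radius and that $\delta^{\zeta'}\le\ell_u/\ell\le\delta^{-\zeta'}$ for every $u$ in this interval. By Lemma~\ref{lem-good} and the Gaussian tail bound for the maximum of Brownian motion, the following holds for each $N$: if $\zeta$ is small enough, then we can choose $K,\eta$ so that $\PP[F_\delta^c]=O(\delta^N)$. By Lemma~\ref{lem-moment} and H\"older's inequality, we can fix $N$ so large that
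\begin{equation}\label{eqn-bad}
\sup_{z\in A}\EE\big[(R(z)+\ell)\mathbf 1_{F_\delta^c}\big]=O(\delta^3).
\end{equation}

\emph{Lower bound.} Take $M=1$ and $\varphi$ as in Lemma~\ref{lem-nonzero}. Assume that $A$ contains a neighborhood of the support of $\varphi$. Let $r=c\delta$, with $c$ small enough that $K_\tau\cap\HH\subset\BB_{\delta/2}$. For small $\delta$ we have $\varphi_\tau\le C\mathbf 1_A$.

Suppose that a path from $z\in A$ escapes $\HH\setminus K_\tau$ and has length less than $R(z)$. Then it enters $\BB_\delta$, so $E_\delta(z)$ occurs. If $u\in[8\delta,\delta^{1-\zeta}]$ is good, then the path meets $\Gamma_u$. By following $\Gamma_u$ from that point we escape $\HH$ at an additional cost of at most $K\ell_u$. Hence on $F_\delta$,
\[
R(z)-R(z,\HH\setminus K_\tau)\le K\delta^{-\zeta'}\ell\,\mathbf 1_{E_\delta(z)} .
\]
By~\eqref{eqn-gain} and~\eqref{eqn-bad}, the left side of~\eqref{eqn-tilt} is at least $c\delta^{2+\zeta'}$. Now let $\zeta\to0$.

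\emph{Upper bound.} Assume $\sigma=0$, so that $s=0$. Let $S_r$ be the event that $K_\tau$ contains a path in $\{r/2<|z|<5r/8\}$ which joins the two components of $\HH\cap\{r/2<|z|<5r/8,\ \im z<\eta r\}$. With positive probability, SLE follows a given simple curve from 0 to within a given accuracy~\cite[Lemma 2.3]{mw}. Moreover, it leaves $\BB_r$ before time $r^2$. So we can fix $M$ large enough that $\PP[S_r]>0$. This probability does not depend on $r$.

Let $z\in A$ and $r\in[8\delta,\delta^{1-\zeta}]$. Suppose that $E_\delta(z)$ occurs and $r$ is good. By~\eqref{eqn-E}, there is a path from $z$ to $\BB_\delta$ of length less than $R(z)$. Let $P$ be this path stopped upon reaching modulus $3r/8$. By (ii), the length of $P$ is less than $R(z)-\ell_r/K$. Consequently $P$ visits none of the points described in (iii), since otherwise we could escape $\HH$ from $z$ at cost less than $R(z)$. So $P$ crosses the annulus with radii $3r/8$ and $3r/4$ at height more than $\eta r$. On $S_r$ it must then hit $K_\tau$, and hence
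\[
R(z)-R(z,\HH\setminus K_\tau)\ge\ell_r/K .
\]

Take $\varphi\ge2$ on a neighborhood of $A$, so that $\varphi_\tau\ge\mathbf 1_A$ for small $r$. Since~\eqref{eqn-gain} is an equality, its integrand is non-negative, and $S_r$ is independent of $h$, we get
\[
\int_A\EE\big[\ell_r\mathbf 1_{E_\delta(z)}\mathbf 1_{\{r\text{ is good}\}}\big]\,dz\le Cr^2 .
\]
Sum over $r\in8^{\mathbb Z}\cap[8\delta,\delta^{1-\zeta}]$ and use~\eqref{eqn-bad}. This shows that the left side of~\eqref{eqn-tilt} is at most $C\delta^{2-2\zeta-\zeta'}$. Again let $\zeta\to0$.
\end{proof}

\subsection{The translation invariant case}

The next lemma treats $a=0$. The conditions on the Euclidean size of the ball will be needed when we apply H\"older's inequality.

\begin{lem}\label{lem-zero}
\begin{enumerate}[(1)]
\item If $A$ and $\rho$ are large enough, then $\int_A\PP_0[E_\delta(w),\ \mcl B_\delta(w)\subset\BB_\rho]\,dw\ge\delta$ for all small $\delta$.
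\item For $s\in[-1/4,0]$ and every $A$, we have $\pi_{0,s}(\delta)\le\delta^{1+o(1)}$.
\item If $\xi\ge2/5$, then for every $A$, uniformly over $\rho\ge1$,
\[
\int_A\PP_0[E_\delta(w),\ \mcl B_\delta(w)\not\subset\BB_\rho]\,dw\le\delta^{1+o(1)}\rho^{-1/9}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
For $y\in[1,2]$, the open ball of radius $R(iy)$ centered at $iy$ is bounded and accumulates at some $x_*\in\RR$. By scaling, there is an $L$ such that for each such $y$ the ball lies in $\BB_L$ with probability at least $1/2$. The ball meets $\BB_\delta(x)$ whenever $|x-x_*|<\delta$. Integrating over $x$ and $y$ and using translation invariance gives (1) for $A\supset[-L-1,L+1]\times[1,2]$ and $\rho\ge2L+1$.

We prove (2) and (3) together, working with $\Phi=\Phi_{0,s}$. Fix a small $\zeta>0$, let $\ep:=\delta^{1-\zeta}$, and take $K,\eta$ from Lemma~\ref{lem-good} with $N=3/\zeta$. Let $\rho_0$ be a large constant depending on $A$. For $\rho\ge\rho_0$, let $H_\rho(w)$ be the event that $K^2R(w)$ is at least the distance between the semicircles of radii $\rho^{1/2}$ and $\rho/2$ centered at $\re w$. For $0\le\rho<\rho_0$, let $H_\rho(w)$ be the whole probability space. Put $q_\rho:=\sup_{w\in A}\PP[H_\rho(w)]$. Let $J(x;w)$ be the event that every geodesic from $w$ to the boundary meets $\BB_\ep(x)$.

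\emph{Step 1: forcing the geodesic to come close to the origin.} Let $w\in A$. Suppose that $E_\delta(w)$ occurs and $\mcl B_\delta(w)\not\subset\BB_\rho$. Then $H_\rho(w)$ occurs, even without the factor $K^2$. Suppose also that $r\in[8\delta,\ep]$ is good. By~\eqref{eqn-E} and (ii), $D_\Phi(w,\Gamma_r)<R(w)-\ell_r/K$.

Fix a smooth radial function $\chi$ with values in $[0,1]$ which equals 1 on $\{1/2\le|z|\le5/8\}$ and is supported in $\{1/4<|z|<7/8\}$. Let $\widetilde\Phi:=\Phi-2\xi^{-1}(\log K)\chi(\cdot/r)$, and let $\widetilde R$ be the corresponding distance to the boundary. The new length of $\Gamma_r$ is at most $\ell_r/K$, so
\[
K^{-2}R(w)\le\widetilde R(w)<R(w).
\]
Lengths of paths which avoid $\BB_r$ are unchanged. Hence $J(0;w)\cap H_\rho(w)$ occurs for $\widetilde\Phi$.

The Dirichlet energy of $\chi(\cdot/r)$ does not depend on $r$. We apply the Cameron--Martin theorem and H\"older's inequality, and sum over $r$, to get
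\begin{equation}\label{eqn-surgery}
\PP[E_\delta(w),\ \mcl B_\delta(w)\not\subset\BB_\rho]\le C\min\{\delta^2,q_\rho\}+C\log(1/\delta)\,\PP[J(0;w)\cap H_\rho(w)]^{1-\zeta}.
\end{equation}

\emph{Step 2: a geodesic comes close to the boundary in few places.} Let $y$ be the imaginary part of a point of $A$. Let $P$ be a geodesic from $iy$ to the boundary, parametrized by its remaining length $t\in(0,R(iy)]$. Call $x\in\RR$ \emph{regular} if some $r\in[8\ep,\ep^{1-\zeta}]$ is good at $x$ and satisfies $|\log\ell_r(x)|\le(\log\ep)^2$. For $x$ in a bounded set, this fails with probability $O(\ep^2)$.

Suppose that $x$ is regular and $P$ meets $\BB_\ep(x)$. When $P$ first hits the path in (i), its remaining length is at most $K\ell_r(x)$. Afterwards it crosses the annulus in (ii). So there is an interval of times contained in $[\ell_r(x)/(2K),K\ell_r(x)]$, of length $\ell_r(x)/(2K)$, during which $P$ lies in $\BB_r(x)$. For small $\ep$ this gives
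\[
\int_{|\log t|\le2(\log\ep)^2}\mathbf 1\big\{|P(t)-x|<\ep^{1-\zeta}\big\}\,\frac{dt}{t}\ge\frac1{2K^2}.
\]
Integrating over $x$ shows that the set of regular $x$ for which $J(x;iy)$ occurs has Lebesgue measure at most $8K^2\ep^{1-\zeta}(\log\ep)^2$. By translation invariance,
\[
\int_A\PP[J(0;w)\cap H_\rho(w)]\,dw\le C\ep^{1-2\zeta}q_\rho+C\min\{\ep^2,q_\rho\}\le C\ep^{1-2\zeta}q_\rho^{1/2}.
\]
Combining this with~\eqref{eqn-surgery} and Jensen's inequality gives
\begin{equation}\label{eqn-zero}
\int_A\PP[E_\delta(w),\ \mcl B_\delta(w)\not\subset\BB_\rho]\,dw\le C\delta^{1-5\zeta}q_\rho^{(1-\zeta)/2}.
\end{equation}
The case $\rho=0$ gives (2).

\emph{Step 3: the bound for $q_\rho$.} Let $s=0$ and $\xi\ge2/5$. By translation we may assume $\re w=0$. Outside an event of probability $O(\rho^{-1/4})$, there is a good $r\in[\rho^{0.9},\rho/2]$ and we have $\min_{1\le u\le\rho}h_u(0)\ge-\log\rho$. Since $Q>2$, the distance in the definition of $H_\rho(w)$ is then at least $\rho^{0.8\xi}/K$. By Lemma~\ref{lem-moment} and Markov's inequality, $q_\rho\le C\rho^{-1/4}+C\rho^{-0.8\xi}\le C\rho^{-1/4}$. Now (3) follows from~\eqref{eqn-zero}.
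\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm-exponents}]
Combine Proposition~\ref{prop-zipper} for $b\in\{\gamma/2,2/\gamma\}$ with parts (1) and (2) of Lemma~\ref{lem-zero}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-lambda}]
Fix a large $A$. Let $a_1:=\gamma/2-2\xi$ and $a_2:=2/\gamma-2\xi$. Then $a_2>\max\{a_1,0\}$, and $a_1$ has the sign of $d_\gamma-4$. Let $\Lambda_i$ be the exponent of $\pi_{a_i}$ in~\eqref{eqn-exponents}. We have
\begin{equation}\label{eqn-algebra}
\Lambda_i=1+\lambda-\xi^2-\xi a_i,\qquad\lambda-\xi^2+\frac{a_1a_2}{4}=\frac32\left(\lambda-\frac16\right).
\end{equation}

Let $F$ be an event determined by the field on $\{\delta/2<|z|<2\rho\}$, modulo additive constant. The event $E_\delta(w)\cap\{\mcl B_\delta(w)\subset\BB_{\rho'}\}$ is of this type for each $\rho'\le\rho$. With $Z:=h_{2\rho}(0)-h_{\delta/2}(0)$, Girsanov's theorem gives $\PP_a[F]=(4\rho/\delta)^{-a^2/4}\,\EE_0[e^{aZ/2}\mathbf 1_F]$. So if $a=\theta a'+(1-\theta)a''$ with $\theta\in[0,1]$, then H\"older's inequality gives
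\begin{equation}\label{eqn-holder}
\PP_a[F]\le\PP_{a'}[F]^\theta\,\PP_{a''}[F]^{1-\theta}\,(4\rho/\delta)^{(a-a')(a''-a)/4}.
\end{equation}
The same inequality holds when $F$ depends on $w$ and each probability is integrated over $w\in A$.

\emph{Part (a).} Apply~\eqref{eqn-holder} to the event in Lemma~\ref{lem-zero}(1), with $\rho$ fixed. Take $a=0$, $a'=a_1$, and $a''\in\{-2,2\}$ with $a_1a''\le0$, so that $\theta=2/(2+|a_1|)$. Bounding $\PP_{a''}[F]$ by 1 and sending $\delta\to0$ gives $1\ge\theta\Lambda_1-|a_1|/2$. Equivalently, $\Lambda_1-a_1^2/4\le1+|a_1|$. By~\eqref{eqn-algebra}, the left side equals $1+\lambda-\gamma^2/16$.

\emph{Part (b).} Here $a_1\le0<a_2$. Apply~\eqref{eqn-holder} to the same event with $(a',a,a'')=(a_1,0,a_2)$. By~\eqref{eqn-algebra},
\[
1\ge\theta\Lambda_1+(1-\theta)\Lambda_2+\frac{a_1a_2}4=1+\frac32\left(\lambda-\frac16\right),
\]
which is the upper bound. For the lower bound, take $b=2\xi$ in Proposition~\ref{prop-zipper} and compare with Lemma~\ref{lem-zero}(2). This gives $m\le1$, i.e., $\lambda\ge\xi^2+\xi s$. Substituting~\eqref{eqn-s} and rearranging yields $\lambda(1-2\xi^2)\ge\xi^2(1/2+\xi^2)$.

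\emph{Part (c).} Suppose that $\lambda<1/6$. Since $Q\le5/\sqrt6$, we then have $\xi>1/\sqrt6>2/5$. Hence $0\le a_1<a_2\le1/\sqrt6$. Split $E_\delta(w)$ according to the smallest $\rho\in\{1,2,4,\dots\}$ for which $\mcl B_\delta(w)\subset\BB_\rho$. Apply~\eqref{eqn-holder} to each piece with $(a',a,a'')=(0,a_1,a_2)$, so that $\theta=1-a_1/a_2>0$. By parts (2) and (3) of Lemma~\ref{lem-zero},
\[
\pi_{a_1}(\delta)\le\delta^{\,\theta+(1-\theta)\Lambda_2-\theta a_1a_2/4+o(1)}\sum_\rho\rho^{\,\theta(a_1a_2/4-1/9)} .
\]
The sum converges because $a_1a_2/4\le1/24$. Therefore $\Lambda_1-(1-\theta)\Lambda_2\ge\theta(1-a_1a_2/4)$. The left side equals $\theta(1+\lambda-\xi^2)$. By~\eqref{eqn-algebra} we get $\lambda\ge1/6$, a contradiction.
\end{proof}

\section{Relating the exponents to Watabiki's prediction}
\label{sec-wat}

The central charge of $\gamma$-LQG is $\mathbf c=25-6Q^2$. In these terms, we have shown that $\lambda\le1/6$ for $\mathbf c\le0$ and $\lambda\ge1/6$ for $\mathbf c\in[0,1]$. The proof also shows what is special about $\mathbf c=0$. There $a_1=0$, so the exponent which comes from cutting along $\mathrm{SLE}_6$ and the exponent which comes from translation invariance describe the same probability.

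Watabiki's prediction is equivalent to $\lambda=\xi^2$; see~\cite{gp}. By~\eqref{eqn-algebra}, the line through $(a_1,\Lambda_1)$ and $(a_2,\Lambda_2)$ has slope $-\xi$ and takes the value $1+\lambda-\xi^2$ at zero. So for a given $\gamma$, the prediction holds if and only if the points $(0,1)$, $(a_1,\Lambda_1)$, and $(a_2,\Lambda_2)$ are collinear.

We expect that $\pi_a(\delta)=\delta^{\Lambda(a)+o(1)}$ for a strictly convex function $\Lambda$ on an interval containing $0$, $a_1$, and $a_2$. This would imply that $d_\gamma$ is strictly larger than Watabiki's value for all $\gamma<\sqrt{8/3}$, and strictly smaller for all $\gamma\in(\sqrt{8/3},2)$. We do not know how to prove this convexity. The estimate~\eqref{eqn-holder} goes in the other direction: it corresponds to concavity of $\Lambda(a)-a^2/4$.

\end{document}
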